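\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\loginv}{\operatorname{loginv}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[No dream algorithm in characteristic $p$]{There is no dream algorithm for resolution of singularities in characteristic $p$}
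\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$, no semicontinuous, functorial singularity invariant that is monotone under restriction and finitely determined can be made to drop by a single equivariant weighted blow-up of its maximal locus. The failure occurs already for hypersurfaces, in dimension $O(\log p)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Weighted resolution of singularities in characteristic 0}

The weighted approach to resolution of singularities rests on one instruction:
\begin{quote}
find the worst singularities, blow them up, and start afresh.
\end{quote}
A procedure in which each such step is an improvement has come to be called a \emph{dream algorithm}.

\begin{theorem}[\cite{ATW,McQuillan,Wlodarczyk-torus,ABQTW}]
In characteristic zero, weighted blow-ups provide dream algorithms for principalization and for resolution, with or without a simple normal crossings boundary.
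\end{theorem}

The algorithms of \cite{ATW} and \cite{ABQTW} are each governed by an invariant, with values in a well-ordered set, and have the following properties.
\begin{enumerate}
\item The invariant and the center are \emph{functorial}.
\item The invariant is \emph{upper semicontinuous}, and the center is supported on its maximal locus.
\item The invariant \emph{drops} after one weighted blow-up.
\item The invariant is \emph{monotone under restriction}: a hypersurface section of a singularity is at least as bad as the singularity.
\item The invariant is \emph{finitely determined}: a strict lower bound for it survives perturbations of sufficiently high order.
\end{enumerate}
Definition \ref{Def:dream} makes these precise and takes them as the meaning of ``dream algorithm''. The method has since been extended to excellent and quasi-excellent schemes of characteristic zero \cite{McQuillan,Temkin,Wlodarczyk-qe}.

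\subsection{Weighted blow-ups in characteristic $p$}

The natural next question is whether the method works in positive characteristic. Abramovich, Quek and Schober raise it in \cite{AQS}, where they resolve plane curves over any field by weighted blow-ups.

The \emph{particular} invariant of \cite{ATW} is known not to work. The umbrella $x^p+ty^p$ has automorphisms moving the origin along the $t$-axis, whereas its lexicographically maximal admissible center is supported at the origin. But the umbrella is easily resolved, so the example leaves open the hope that a better invariant exists.

That hope has recently become more plausible. Perry and Schreieder \cite{PS} sketch a proof of resolution when the characteristic is large compared with the dimension. They also report an anonymous Lean project containing a proof in every positive characteristic, which we have not examined.

\subsection{No invariant works}

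\begin{theorem}[Nonexistence of dream algorithms]\label{Th:main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $h$ be the smallest integer with $2^h>p$.
\begin{enumerate}
\item There is no dream principalization algorithm over $k$ in dimension $3h+6$.
\item There is no dream resolution algorithm for reduced hypersurfaces over $k$ in ambient dimension $9h+20$.
\end{enumerate}
\end{theorem}

Thus in no positive characteristic is there a dream algorithm for all dimensions. Moreover, dream principalization in dimension $n$ requires $p\geq 2^{\lfloor n/3\rfloor-2}$, so in large characteristic the method cannot reach a bound on $p$ that is subexponential in the dimension.

\begin{remark}
We make no assumption on how the invariant is computed. It need not begin with the order, or involve derivatives or maximal contact, and it may depend on the exceptional divisor. The weights are arbitrary, so ordinary blow-ups are allowed, as are weights divisible by $p$.
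\end{remark}

\begin{remark}
The theorem is an obstruction to a method. It does not exclude resolution of singularities in characteristic $p$, or even functorial resolution. It also uses all five properties above: we do not know whether (1)--(3) alone are consistent in characteristic $p$. We do not show that the logarithmic bound is optimal.
\end{remark}

\subsection{Reduction to three moves}

We show that any dream invariant satisfies three inequalities on ideals $(z_1^{a_1},\dotsc,z_m^{a_m})$. Think of $1/a_i$ as the weight of $z_i$. Up to arbitrarily small errors, the invariant does not increase under the following moves.
\begin{enumerate}
\item Transfer weight from a variable to a heavier one.
\item Replace four variables of weight $\delta$ by one of weight $2\delta$. Here the invariant strictly decreases.
\item Given two variables of equal weight, introduce a new variable of weight $\delta$ and lower the weight of one of the two by $\delta/p$.
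\end{enumerate}
Only the third move uses the characteristic. Taken alone it increases the total weight. However, the second move halves the total weight of the new variables, and after $h$ halvings it is less than the weight removed. This produces a closed cycle along which the invariant strictly decreases.

Section \ref{Sec:dream} gives the definitions and Section \ref{Sec:cycle} the cycle. The moves are established in Sections \ref{Sec:discard} and \ref{Sec:moves}, and hypersurfaces are treated in Section \ref{Sec:hyper}.

\subsection{Sources of the ideas}

The observation about the umbrella is not ours; we believe it is due to W{\l}odarczyk. In characteristic zero the Whitney umbrella is used in \cite{ATW} to explain why smooth centers are inadequate for a dream algorithm. Increases and cycles of the classical residual order in characteristic $p$ were found by Moh \cite{Moh} and Hauser--Perlega \cite{HP}; those results concern one specific invariant. Our use of auxiliary variables in Section \ref{Sec:discard} is a variant of Hironaka's trick of test blow-ups, with the centers now chosen by an unknown algorithm.

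\section{Dream algorithms}\label{Sec:dream}

We work over an algebraically closed field $k$, and all points are closed.

\subsection{Centers and weighted blow-ups}

A \emph{triple} $(Y,D,\cI)$ consists of a smooth variety, a simple normal crossings divisor, and a nonzero ideal. In a \emph{smooth morphism of triples}, the divisor and the ideal on the source are pulled back from the target.

A \emph{center} $J$ on $(Y,D)$ is a descending sequence of ideals $J_\nu$, $\nu\in\ZZ$, of the following local form. Away from the \emph{support} $V(J_1)$ they are all trivial. Near a point of the support there are parameters $\xi_i$, including equations of the components of $D$ through the point, and integer weights $u_i\geq 0$, such that $J_\nu$ is generated by the monomials of weight at least $\nu$. We say that $J$ is \emph{monomial} in these parameters.

As in \cite{Wlodarczyk-torus} and \cite[Section 2.4]{ABQTW}, put $B=\operatorname{Spec}_Y\bigoplus_\nu J_\nu$. It is smooth, with local coordinates $s,\xi_i'$ satisfying $\xi_i=s^{u_i}\xi_i'$. Its divisor is the union of $V(s)$ and the preimage of $D$. Let $B_+$ be the complement of the locus where all $\xi_i'$ of positive weight vanish. The weighted blow-up is $[B_+/\GG_m]$, and we compute invariants on its smooth cover $B_+$. The \emph{weak transform} is $\cI'=s^{-\ell}\cI\cO_B$, where locally $\ell$ is the largest integer with $\cI\subset J_\ell$. For a hypersurface this is the proper transform.

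\subsection{The axioms}

For $y\in Y$, let $\fr_y\subset\cO_{Y,y}$ be generated by equations of the components of $D$ through $y$.

\begin{definition}\label{Def:dream}
A \emph{dream principalization algorithm in dimension $n$} consists of a well-ordered set $\Gamma$, a function $y\mapsto\inv_y(\cI)\in\Gamma$ on each triple of dimension at most $n+1$, and a center $J$ on each triple of dimension at most $n$ with $\cI\neq(1)$, subject to the following conditions.
\begin{enumerate}[(D1)]
\item The invariant is preserved by smooth morphisms of triples, and the center is preserved by isomorphisms of triples.
\item The invariant is upper semicontinuous. The support of $J$ is its maximal locus, and lies in $V(\cI)$.
\item The maximum of $\inv(\cI')$ on $B_+$ is less than the maximum of $\inv(\cI)$ on $Y$.
\item If $H\ni y$ is a smooth hypersurface transverse to $D$ and $\cI|_H\neq0$, then
$$\inv_y(\cI|_H)\geq\inv_y(\cI).$$
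\item For each triple and each $\gamma\in\Gamma$ there is $N$ with the following property. If $\inv_y(\cI)>\gamma$, and $\cI_1$ agrees with $\cI$ at $y$ modulo $\fr_y^N$, then $\inv_y(\cI_1)>\gamma$.
\end{enumerate}
A \emph{dream resolution algorithm for hypersurfaces} is defined in the same way, with two changes. We consider only ideals of reduced hypersurfaces containing no component of $D$, and we require a center only when the hypersurface is singular.
\end{definition}

Since $\Gamma$ is well ordered and $Y$ is noetherian, the invariant takes finitely many values on a triple, and each locus $\{\inv\leq\gamma\}$ is open. By the \emph{center at $y$} we mean the center of the open subtriple $\{\inv\leq\inv_y\}$. It passes through $y$ and is preserved by every automorphism of the triple.

The next proposition is not needed for Theorem \ref{Th:main}. It shows that the definition describes the existing algorithm.

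\begin{proposition}
In characteristic zero, the invariant $\loginv^*$ and the centers of \cite{ABQTW} satisfy {\rm(D1)--(D5)}.
\end{proposition}

\begin{proof}
For (D1)--(D3) see \cite[Section 4.1 and Theorem 4.2.1]{ABQTW}. Give the zero ideal the largest value.

For (D4), we show by induction on the dimension that $\loginv^*(\cI_H)\geq\loginv^*(\cI)$ for any $\cI_H\subset\cI|_H$, allowing also $H=Y$. The logarithmic order of $\cI_H$ is at least that of $\cI$, and we may assume equality. If the order is finite, a maximal contact element of $\cI_H$ lifts to one of $\cI$. The coefficient ideal of $\cI_H$ lies in the restriction of that of $\cI$, so induction applies. If the order is infinite, the monomial saturations satisfy the same inclusion. The same induction without boundary then compares their nonlogarithmic invariants.

For (D5), the case $H=Y$ reduces us to $\cI_1=\cI+\fr_y^N$. Logarithmic derivations preserve $\fr_y^N$. So the finite entries of the invariant are unchanged, and the final monomial ideal of $\cI_1$ lies in $\cQ+\fr_y^N$, where $\cQ$ is that of $\cI$, possibly zero. The nonlogarithmic invariant is the lexicographic maximum over admissible centers \cite[Section 5]{ATW}. If that of $\cQ$ is $(c_1,\dotsc,c_m)$, then that of $\cQ+\fm_y^N$ is at least $(c_1,\dotsc,c_m,N,\dotsc,N)$ for large $N$. The resulting lower bound eventually exceeds any $\gamma<\loginv^*_y(\cI)$. One $N$ serves for all $y$, since the invariant takes finitely many values.
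\end{proof}

\subsection{Specialization}

From now until Section \ref{Sec:hyper}, we assume that $k$ has characteristic $p$ and that we are given a dream principalization algorithm in dimension $3h+6$.

\begin{lemma}\label{Lem:special}
Let $\dim Y\leq 3h+6$ and $y\in Y$.
\begin{enumerate}
\item Let $\widetilde\cI$ be an ideal on $(Y\times\AA^1,D\times\AA^1)$ with nonzero restriction $\cI_0$ to $Y\times\{0\}$. Suppose that near $(y,\kappa)$, for each $\kappa\neq0$, there is a smooth morphism of triples to $(Y,D,\cI_1)$ taking $(y,\kappa)$ to $y$. Then $\inv_y(\cI_0)\geq\inv_y(\cI_1)$.
\item If $0\neq\cI_0\subset\cI_1$ then $\inv_y(\cI_0)\geq\inv_y(\cI_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For general $\kappa$, conditions (D4), (D2) and (D1) give
$$\inv_y(\cI_0)\geq\inv_{(y,0)}(\widetilde\cI)\geq\inv_{(y,\kappa)}(\widetilde\cI)=\inv_y(\cI_1).$$
For (2), take $\widetilde\cI=\cI_0+\kappa\cI_1$, with $\kappa$ the coordinate on $\AA^1$.
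\end{proof}

\section{The invariant cannot drop}\label{Sec:cycle}

\subsection{Three moves}

Put $d=3h+4$. Let $Y=\AA^d\times\AA^2$, with coordinates $z_1,\dotsc,z_d,r_1,r_2$ and divisor $D=V(r_1r_2)$. For polynomials $f_i\in k[z]$, let $\Phi(f_1,\dotsc,f_m)$ be the invariant at the origin of the ideal they generate on $Y$. It is unchanged by permuting the $z_i$.

Let $M$ be a large multiple of $p^2$. For real $\alpha>0$, let $e(\alpha)$ be the smallest multiple of $p^2$ strictly greater than $pM/\alpha$. Then $e$ is nonincreasing, and $pM/e(\alpha)\to\alpha$ as $M\to\infty$. Divisibility by $p^2$ matters only in Section \ref{Sec:hyper}. For $m\leq d-1$ set
$$\<\alpha_1,\dotsc,\alpha_m\>=\Phi\bigl(z_1^{e(\alpha_1)},\dotsc,z_m^{e(\alpha_m)},z_d^{pM}\bigr).$$
Entries equal to $0$ are omitted. The symbol $*$ stands for a list of further entries, the same on both sides of an inequality.

\begin{proposition}\label{Prop:moves}
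For fixed lists of length at most $d-1$ and all sufficiently large $M$:
\begin{enumerate}
\item $\<\alpha,\beta,*\>\geq\<\alpha',\beta',*\>$ if $\alpha,\beta>0$, $\alpha'\geq\max(\alpha,\beta)$, $\beta'\geq0$ and $\alpha'+\beta'>\alpha+\beta$.
\item $\<\alpha,\alpha,\alpha,\alpha,*\> > \<\alpha',*\>$ if $\alpha'>2\alpha>0$.
\item $\<1,*\>\geq\<\alpha,\beta,*\>$ if $0<\alpha,\beta\leq1$ and $\alpha+\beta/p>1$.
\end{enumerate}
\end{proposition}

\subsection{The cycle}

\begin{proof}[Proof of Theorem \ref{Th:main}(1) given Proposition \ref{Prop:moves}]
Since $2^h>p$, there is $\theta>2$ with $\theta^h<4^h/p$. Put $\delta=4^{-h}$, and choose $\epsilon$ and $\alpha$ with
$$\theta^h\delta/4^h<\epsilon<\delta/p,\qquad 1-\delta/p<\alpha<1-\epsilon.$$
Note that $4^h\epsilon<1/p\leq1/2$. For $\epsilon<v\leq1/2$, moves (3) and (1) give
$$\<1,v,*\>\geq\<\alpha,\delta,v,*\>\geq\<1,v-\epsilon,\delta,*\>.$$
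Call this a \emph{round}. Start from $\<1,1/2\>$ and perform $4^h$ rounds. Whenever four of the added entries equal $\theta^j\delta$, use move (2) to replace them by one entry $\theta^{j+1}\delta$.

The added entries count the rounds in base $4$. Before each round there are at most $3h$ of them, so no list is longer than $3h+3=d-1$. At the end, the only added entry is $\theta^h\delta$. As move (2) has been used, we obtain
$$\<1,1/2\> > \<1,\ 1/2-4^h\epsilon,\ \theta^h\delta\>\geq\<1,1/2\>.$$
The last inequality is move (1) with $\beta'=0$, which applies since $\theta^h\delta<4^h\epsilon$. Finitely many moves are involved, so one $M$ serves for all of them. This is a contradiction.
\end{proof}

\section{Discarding terms}\label{Sec:discard}

In characteristic zero the invariant is unchanged on passing to the weighted normal cone of the center. We now derive a weak form of this fact from the axioms, for a few very symmetric ideals.

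\subsection{Test systems}

Write $Q=z_1z_2+z_3z_4$ and $g=x^p+ty^p$, where $x,y,t$ denote three of the variables $z_i$.

\begin{definition}
A \emph{test system} is a list $f_1,\dotsc,f_m$ of at most $d+1$ nonconstant polynomials in $k[z]$ without a common factor, of one of the following types:
\begin{enumerate}[(a)]
\item a list of monomials;
\item $Q^c,\fc$, or $Q^c,z_1^a,z_2^a,z_3^a,z_4^a,\fc$;
\item $g^M,y^a,\fc$;
\item $g^M,y^a,t^b,\fc$, with $b>M$.
\end{enumerate}
Here $\fc$ is a list of powers of distinct further variables. The integers $a,b,c,M$, and the exponents in $\fc$ and in type (a), are multiples of $p^2$.

A weight vector $w\in\RR_{\geq0}^d$ is \emph{balanced} if, in type (b), it gives $z_1,\dotsc,z_4$ equal weights, and, in type (c), it satisfies $w(t)=0$ and $w(x)\leq w(y)$. There is no condition in types (a) and (d).
\end{definition}

\begin{proposition}\label{Prop:discard}
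For each test system $f_1,\dotsc,f_m$ there is a balanced $w$ with the following properties.
\begin{enumerate}
\item Every term of every $f_i$ has $w$-weight at least $1$.
\item Let $f_i^\flat$ be obtained from $f_i$ by deleting any set of terms of weight greater than $1$. If all $f_i^\flat$ lie in an ideal $I_1$ generated by a test system, then $\Phi(f_1,\dotsc,f_m)\geq\Phi(I_1)$.
\end{enumerate}
\end{proposition}

To prove this we add a high power of $r_1r_2$ to the ideal and let the algorithm run. We first describe a single step.

\subsection{Equivariant centers}

\begin{lemma}\label{Lem:equivariant}
Let a diagonalizable group $A$ act on a smooth variety, preserving a center $J$ and fixing a point of its support. Let $\xi_i,\eta_j$ be parameters at that point, where the $\xi_i$ are eigenfunctions with distinct nontrivial characters and the $\eta_j$ are invariant. Assume that $J$ is monomial in some system of parameters containing the $\eta_j$.

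Then, in the completed local ring, $J$ is monomial in parameters $\tilde\xi_i,\eta_j$, where $\tilde\xi_i\equiv\xi_i\bmod\fm^2$ is an eigenfunction with the character of $\xi_i$. If $A$ is finite and connected, the $\tilde\xi_i$ can be taken in the local ring itself.
\end{lemma}

\begin{proof}
The image of $J_\nu$ in $\fm/\fm^2$, for $\nu\geq1$, is $A$-stable. It is therefore spanned by some of the $\xi_i$ and by the $\eta_j$ of weight at least $\nu$. Let $u_i$ be the largest $\nu$ for which $\xi_i$ lies in this image, or $0$ if there is none. Lift $\xi_i$ to $J_{u_i}$ and let $\tilde\xi_i$ be the appropriate eigencomponent of the lift. It lies in $J_{u_i}\widehat\cO$. If $A$ is finite and connected, it grades the local ring, and no completion is needed.

The new parameters have the same list of weights as a system defining $J$. An automorphism of $\widehat\cO$ taking the latter to the former, weight by weight, maps each $J_\nu\widehat\cO$ into itself. It maps it onto itself because $\widehat\cO$ is noetherian.
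\end{proof}

To a test system we attach a torus $T$ acting diagonally on $\AA^d$. It has one factor $\GG_m$ for each variable outside $Q$ or $g$. In type (b) it also has the factor $\{\tau_1\tau_2=\tau_3\tau_4\}\subset\GG_m^4$. In types (c) and (d) it also has a factor $\GG_m^2$ acting on $x,y,t$ with characters
$$(1,1),\qquad(1,0),\qquad(0,p).$$
Each $f_i$ is an eigenfunction. In every type, $z_i$ is the only monomial of $k[z]$ with the character of $z_i$, and $1$ is the only invariant monomial.

\subsection{One step of the algorithm}

Fix a test system. Let $W_1,W_2\in\NN^d$ be balanced, and let $L_1,L_2\in\NN$ be such that every term of every $f_i$ has $W_j$-weight at least $L_j$. Write $r^Wz$ for the tuple with entries $r_1^{W_1(z_i)}r_2^{W_2(z_i)}z_i$. The \emph{twist} with data $W,L$ and $(m_1,m_2)\in\NN^2$ is the ideal
$$\bigl(r^{-L}f_1(r^Wz),\ \dotsc,\ r^{-L}f_m(r^Wz),\ r_1^{m_1}r_2^{m_2}\bigr)\subset\cO_Y.$$

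\begin{lemma}\label{Lem:step}
Let $\cI$ be a twist with $m_1,m_2>0$, or let $\cI=(f_1,\dotsc,f_m)$ and $W=0$, $L=0$. There are weights $u\in\NN^d$ on the $z_i$ and $\rho_1,\rho_2\in\NN$ on $r_1,r_2$ such that:
\begin{enumerate}
\item The least weight $\ell$ of a term of a generator of $\cI$ is positive.
\item The vector $u+\rho_1W_1+\rho_2W_2$ is balanced.
\item Let $\cI'$ be the weak transform on $B=\operatorname{Spec}k[s,z',r']$ for these weights. Take a coordinate of positive weight which is either some $r_j'$ or, in type {\rm(b)}, $z_1'$. Let $q$ be the point where it equals $1$ and all other coordinates vanish. Then $\inv_q(\cI')<\inv_0(\cI)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The triple is preserved by $T\times\GG_m^2$, where $\sigma\in\GG_m^2$ acts by $r\mapsto\sigma r$, $z\mapsto\sigma^{-W}z$. Each of the coordinates $z_i,r_j$ is the only monomial with its character. By Lemma \ref{Lem:equivariant}, the center $J$ at the origin is monomial in $z,r$. Let $u,\rho$ be its weights. Then (1) follows from (D2), and (3) from (D3).

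We check (2). In type (b), the permutations of $z_1,\dotsc,z_4$ preserving $Q$ act transitively on these variables. They preserve $\cI$, hence $J$, so $u$ is balanced.

In type (c), put $R=r_1^{W_1(y)-W_1(x)}r_2^{W_2(y)-W_2(x)}$, which is a polynomial. For $\omega\in k$ the automorphism
$$x\mapsto x+\omega Ry,\qquad t\mapsto t-\omega^p$$
fixes every generator of $\cI$, because $k$ has characteristic $p$. These automorphisms therefore preserve $J$. The orbit of the origin is the $t$-axis, so the axis lies in the support and $u(t)=0$.

Now $x$ is a section of $J_{u(x)}$ near the origin, hence at a general point of the axis. Pulling back by the automorphism shows that $x+\omega Ry\in J_{u(x)}$ at the origin for general $\omega$. So $Ry$ has weight at least $u(x)$, which is the remaining inequality in (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:discard}]
Put $\gamma=\Phi(f_1,\dotsc,f_m)$ and fix an integer $\mu\geq1$. Start with the twist $W=0$, $L=0$, $m_1=m_2=2\mu$. By Lemma \ref{Lem:special}(2), its invariant at the origin is at most $\gamma$.

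Suppose we have a twist with $m_j\geq\mu$ and $L_j+m_j\geq2\mu$ for $j=1,2$. Apply Lemma \ref{Lem:step}. As $r_1^{m_1}r_2^{m_2}$ has positive weight, we may assume $\rho_1>0$, exchanging $r_1$ and $r_2$ if necessary. Let $q$ be the point with $r_1'=1$. Near $q$, the morphism
$$B\to Y,\qquad(s,z',r_1',r_2')\mapsto\bigl((r_1')^{W_1}z',\ s,\ r_2'\bigr)$$
is smooth, respects the divisors, and takes $q$ to $0$. Under it, $\cI'$ is the pullback of the twist in which $W_2,L_2,m_2$ are unchanged and $W_1,L_1,m_1$ are replaced by
$$u+\rho_1W_1+\rho_2W_2,\qquad\rho_1L_1+\rho_2L_2+\ell,\qquad\rho_1m_1+\rho_2m_2-\ell.$$
The new twist has a smaller invariant and still satisfies $L_j+m_j\geq2\mu$.

Since $\Gamma$ is well ordered, this cannot continue indefinitely. We therefore reach a twist $\cI_\mu$ with $m_1<\mu$. It satisfies
$$\inv_0(\cI_\mu)\leq\gamma,\qquad L_1>\mu,\qquad m_2\geq\mu.$$
Let $w_\mu$ be obtained from $W_1/L_1$ by replacing each entry larger than $2$ by $2$. It is balanced and gives every term of every $f_i$ weight at least $1$. Pass to a subsequence along which $w_\mu$ converges. Its limit $w$ is balanced and satisfies (1).

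For (2), fix $N$. There is $\eta>0$ such that, for large $\mu$ in the subsequence, every deleted term has $w_\mu$-weight at least $1+\eta$. In $\cI_\mu$ such a term carries a power of $r_1$ with exponent at least $\eta\mu$. Hence, for large $\mu$, the ideal $\cI_\mu$ lies in the restriction to $\kappa=0$ of
$$\widetilde\cI=\Bigl((r+\kappa)^{-L}f_i^\flat\bigl((r+\kappa)^Wz\bigr)\ \ (1\leq i\leq m),\quad r_1^N,\ r_2^N\Bigr),$$
where $r+\kappa=(r_1+\kappa,r_2+\kappa)$. Near $(0,\kappa)$ with $\kappa\neq0$, this is the pullback of $(f_1^\flat,\dotsc,f_m^\flat,r_1^N,r_2^N)$ by the smooth morphism $(z,r,\kappa)\mapsto((r+\kappa)^Wz,r)$. Lemma \ref{Lem:special} gives
$$\gamma\geq\inv_0(f_1^\flat,\dotsc,f_m^\flat,r_1^N,r_2^N)\geq\inv_0\bigl(I_1+(r_1^N,r_2^N)\bigr).$$
This holds for every $N$, so $\gamma\geq\Phi(I_1)$ by (D5).
\end{proof}

\section{Proof of the three moves}\label{Sec:moves}

We now prove Proposition \ref{Prop:moves}. We write $\fc$ for the generators that take no part in a move. By Lemma \ref{Lem:special}(2), adding a generator does not increase $\Phi$.

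\subsection{Transferring weight}

Put $a=e(\alpha)$, $b=e(\beta)$, $a'=e(\alpha')$ and $b'=e(\beta')$. If $\beta'=0$, take $b'=\infty$ and omit $z_2^{b'}$ below. We have $a'\leq a,b$. For large $M$ there is a multiple $c$ of $p^2$ with
$$c\,(1/a+1/b)<1<c\,(1/a'+1/b').$$
Add the generator $(z_1z_2)^c$ to $z_1^a,z_2^b,\fc$ and apply Proposition \ref{Prop:discard}. Since $(z_1z_2)^c$ has weight at least $1$, one of $z_1^a,z_2^b$ has weight greater than $1$ and may be deleted. After exchanging the two variables if necessary, the other lies in $(z_1^{a'})$. Thus
$$\Phi(z_1^a,z_2^b,\fc)\geq\Phi\bigl(z_1^{a'},z_2^{b'},(z_1z_2)^c,\fc\bigr).$$
Apply the proposition again, to the system on the right. Now $(z_1z_2)^c$ has weight at least $c(1/a'+1/b')>1$ and may be deleted. This proves (1).

\subsection{Merging four variables}

Put $a=e(\alpha)$ and $c=e(\alpha')$, so that $a>2c$ for large $M$. Apply Proposition \ref{Prop:discard} to $Q^c,z_1^a,\dotsc,z_4^a,\fc$. The four variables have equal weights, which are at least $1/(2c)$. All four powers may therefore be deleted:
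$$\Phi(z_1^a,\dotsc,z_4^a,\fc)\geq\Phi(Q^c,\fc).$$
Next apply Lemma \ref{Lem:step} to $\cI=(Q^c,\fc)$. The weights of $z_1,\dotsc,z_4$ are equal and positive, so $\inv_q(\cI')<\Phi(Q^c,\fc)$ at the point $q$ with $z_1'=1$.

Consider the line through $q$ along which only $s$ varies. Where $s\neq0$, the morphism $B\to Y$ is smooth and takes this line to the punctured $z_1$-axis. There $Q$ can replace $z_2$ as a coordinate, so the invariant is $\Phi(z_2^c,\fc)$. By semicontinuity,
$$\Phi(z_2^c,\fc)\leq\inv_q(\cI')<\Phi(Q^c,\fc).$$
This proves (2).

\subsection{The umbrella}

Let $x=z_d$, let $y$ be the variable with entry $1$, and let $t$ be an unused variable. Put $a=e(\alpha)$ and $b=e(\beta)>M$. Restricting to $t=0$ and using (D4) and (D1), we get
$$\Phi(x^{pM},y^{e(1)},\fc)\geq\Phi(g^M,y^{e(1)},\fc).$$
Apply Proposition \ref{Prop:discard} to the system on the right, which has type (c). We have $w(t)=0$, and $t^My^{pM}$ is a term of $g^M$, so $pM\,w(y)\geq1$. As $e(1)>pM$, the generator $y^{e(1)}$ may be deleted. Hence
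$$\Phi(g^M,y^{e(1)},\fc)\geq\Phi(g^M,y^a,t^b,\fc).$$
Apply the proposition to this last system, which has type (d). For large $M$,
$$w(t^My^{pM})\geq M/b+pM/a>1,$$
since the middle expression tends to $\beta/p+\alpha$. Also $w(x^{pM})\geq1$. So every term of $g^M$ other than $x^{pM}$ has weight greater than $1$, and
$$\Phi(g^M,y^a,t^b,\fc)\geq\Phi(x^{pM},y^a,t^b,\fc).$$
This proves (3), and completes the proof of Theorem \ref{Th:main}(1). \qed

\begin{remark}
We have not used the requirement that centers be adapted to $D$, since symmetry forced them to be monomial. Thus Theorem \ref{Th:main}(1) also holds for algorithms without a boundary, as in \cite{ATW}, with $\fr_y$ replaced by the maximal ideal in (D5).
\end{remark}

\section{The hypersurface analogue}\label{Sec:hyper}

We prove Theorem \ref{Th:main}(2). Assume given a dream resolution algorithm for hypersurfaces in dimension $9h+20$. We use it to define an invariant of ideals for which the preceding argument works.

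\subsection{The invariant of a general member}

Let $F_1,\dotsc,F_n$ be functions on a smooth variety $Z$ with a simple normal crossings divisor, whose common zero locus has codimension at least $2$. Put
$$F=\sum\lambda_iF_i,\qquad X=V(F)\subset Z\times\AA^n.$$
The hypersurface $X$ is reduced and contains no component of the divisor. Define
$$\inv_y(F_1,\dotsc,F_n)=\min_{\lambda\in\AA^n}\inv_{(y,\lambda)}(X).$$
The minimum is attained on a dense open set of $\lambda$.

Multiplying an $F_i$ by a unit, or appending an element of the ideal to the list, replaces $X$ by its pullback under a smooth surjection over $Z$. So neither operation changes the invariant. Compatibility with smooth morphisms, upper semicontinuity and (D4) are inherited from the hypersurfaces. We used (D5) only to append $r_1^N,r_2^N$ to a list. That case follows from (D5) for $X\times\AA^2$, since $N$ is independent of the point.

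Every list whose invariant was taken above has zero locus of codimension at least $2$. Indeed, this holds for test systems and for lists containing $r_1^N,r_2^N$, and it is preserved by weak transforms and by enlarging the ideal. The lists on $Y$ have at most $d+3$ members. The largest variety needed arises in Lemma \ref{Lem:special}(2), and has dimension at most $(d+3)+2(d+3)=9h+21$.

Centers entered the argument only through Lemma \ref{Lem:step}. It remains to prove that lemma for the new invariant.

\subsection{One step for hypersurfaces}

\begin{proof}[Proof of Lemma \ref{Lem:step} for the new invariant]
Form $X\subset Y\times\AA^n$ from the given generators of $\cI$. It is singular along $\{0\}\times\AA^n$. Let $J$ be the center at a general point $(0,\lambda^0)$ of this subspace. Near that point its support contains the subspace. Since $J$ is adapted to $D$, it is monomial in a system of parameters containing the $r_j$ and the $\lambda_i-\lambda_i^0$, the latter with weight $0$.

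\smallskip
\emph{The coordinates of the center.} Let $T$ act trivially on $r$, and on $\lambda_i$ by the inverse of the character of $F_i$. Then $T(k)$ preserves $J$. As $T$ is smooth, so does every subgroup scheme of $T$. Take $A=T[p^2]$. It is finite and connected, and it acts trivially on the $\lambda_i$, because the characters of the $F_i$ are divisible by $p^2$. Its characters on the $z_i$ are distinct and nontrivial. Lemma \ref{Lem:equivariant} now provides parameters $\tilde z_i$ for $J$.

If $z_i$ lies outside $Q$ or $g$, every monomial with its $A$-character is divisible by $z_i$. So we may take $\tilde z_i=z_i$.

In type (b), the functions $\tilde z_1,\dotsc,\tilde z_4$ lie in the ideal $(z_1,\dotsc,z_4)$, and generate it by Nakayama's lemma. Their weights are read off from the images of the $J_\nu$ in the cotangent space, so they do not depend on the general point $\lambda^0$. The permutations preserving $Q$ extend to automorphisms of $X$ by permuting the $\lambda_i$. Hence the four weights are equal, and again we may take $\tilde z_i=z_i$.

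In types (c) and (d), the monomial $x^iy^jt^l$ has character $(i+j,i+pl)$ modulo $p^2$. If this is the character of $x$, then $i\equiv1\bmod p$. If it is the character of $y$, then $j\equiv1\bmod p$. If it is the character of $t$ and $l=0$, then $i\equiv p$ and $j\equiv-p\bmod p^2$. So we may take
$$\tilde x=x,\qquad\tilde y=y,\qquad\tilde t=t+\phi\quad\text{with }\phi\in(xy).$$
Let $v$ denote the weighted order with respect to $J$. Put $u(z_i)=v(z_i)$, $\rho_j=v(r_j)$ and $\ell=v(F)$. By (D2), $\ell>0$.

\smallskip
\emph{The monomial case.} In type (c), the automorphisms $x\mapsto x+\omega Ry$, $t\mapsto t-\omega^p$ used before fix $F$. They show that $v(\tilde t)=0$ and that $u+\rho_1W_1+\rho_2W_2$ is balanced. Whenever $v(\phi)\geq v(\tilde t)$, and in particular in type (c), we may take $\tilde t=t$.

In all the cases considered so far, $J$ is thus pulled back from a monomial center on $Y$. The proper transform of $X$ is the general member of $\cI'$, and the lemma follows from (D3).

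\smallskip
\emph{The remaining case.} Suppose the type is (d) and $v(\phi)<v(\tilde t)$. Then the initial form $\operatorname{in}(t)=-\operatorname{in}(\phi)$ is divisible by $x$. We claim that every term of every $F_i$ still has $(u,\rho)$-weight at least $\ell$.

Let $F_1$ and $F_2$ be the twists of $g^M$ and $t^b$. Setting $x=0$ or $y=0$ does not lower the weighted order of $F$, and it identifies $t$ with $\tilde t$. It follows that the $x^{pM}$-term of $F_1$, and every generator other than $F_1,F_2$, has weight at least $\ell$. Therefore $v(\lambda_1F_1+\lambda_2F_2)\geq\ell$.

Suppose that $v(F_1)$ or $v(F_2)$ is less than $\ell$. Then the two are equal, and the initial forms of $F_1$ and $F_2$ agree up to a unit. Since the $x^{pM}$-term has weight at least $\ell$, these initial forms are, up to monomials in $r$,
$$\operatorname{in}(t)^My^{pM}\qquad\text{and}\qquad\operatorname{in}(t)^b.$$
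Comparing orders of vanishing along $x=0$ gives $b=M$, which is excluded. So $v(F_1),v(F_2)\geq\ell$. As $F_1$ is a Laurent monomial in $r$ times a power of a binomial, and its $x^{pM}$-term has weight at least $\ell$, all its terms do. This proves the claim. Since $v(F)=\ell$, the least weight of a term is exactly $\ell$, which gives (1). Part (2) is vacuous in type (d).

For (3), let $F'(s,x',y',t',\dotsc)$ be the general member of the weak transform $\cI'$ for the weights $u,\rho$. Let $B_J$ be the space $B$ attached to the actual center $J$. On it, the proper transform of $X$ is defined by $F'(s,x',y',\tau,\dotsc)$, where $\tau=t/s^{u(t)}$ is a regular function in the ideal $(\tilde t',x')$. Thus $\tau$ vanishes at the point $\tilde q$ over $(0,\lambda^0)$ where $r_j'=1$ and $s$ and the other primed coordinates vanish.

On $B_J\times\AA^1$, the function $F'(s,x',y',\tau+\kappa,\dotsc)$ is a smooth pullback of $F'$, and its restriction to $\kappa=0$ defines the proper transform $X'$. By (D1), (D4) and (D3),
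$$\inv_q(\cI')\leq\inv_{(q,\lambda^0)}(V(F'))\leq\inv_{\tilde q}(X')<\inv_{(0,\lambda^0)}(X)=\inv_0(\cI).$$
This proves the lemma, and with it Theorem \ref{Th:main}(2).
\end{proof}

\end{document}
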